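\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\hc}{\mathfrak{f}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\U}{{\rm U}}
\newcommand{\Sr}{{\rm S}}
\newcommand{\W}{{\rm W}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\di}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\ze}{\zeta}
\newcommand{\cri}{{\rm cri}}
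\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Classical invariants and Sugawara operators\\ for orthosymplectic Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every orthosymplectic Lie superalgebra $\g=\osp_{M|2n}$, we prove that each homogeneous $\g[t]$-invariant of the symmetric algebra of $t^{-1}\g[t^{-1}]$ is the symbol of a Segal--Sugawara vector. We also find the bigraded Hilbert series of the invariants. It shows that the conjectured affine Chevalley theorem holds exactly when $M$ is odd or $M=2$ (for $M,n\geqslant1$). We deduce that the Sugawara operators span a dense subspace of the centre of the completed enveloping algebra at the critical level, and that the Feigin--Frenkel centre is the centraliser of its quadratic element.
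\end{abstract}

\section{Introduction}

Suppose that $\g$ is a finite-dimensional complex Lie superalgebra with a nondegenerate even invariant form, and let $\wh\g=\g[t,t^{-1}]\oplus\CC K$ be its affinisation. Set $\g_-=t^{-1}\g[t^{-1}]$. The vacuum module $V_{\cri}(\g)$ at the critical level is isomorphic to $\U(\g_-)$ as a vector space. Its $\g[t]$-invariants, the {\em Segal--Sugawara vectors}, form a commutative subalgebra $\z(\wh\g)$ of $\U(\g_-)$. Their symbols belong to the algebra of {\em classical invariants} $\Ic=\Sr(\g_-)^{\g[t]}$.

For a simple Lie algebra $\g$, the theorem of Feigin and Frenkel \cite{ff} gives the equality
\begin{equation}\label{ff}
\gr\z(\wh\g)=\Ic;
\end{equation}
see \cite[Sec.~8.1]{f}, and \cite{m} for explicit generators. It is this form of the theorem that is used to find the centre of the completed enveloping algebra of $\wh\g$ \cite[Sec.~4.3]{f}, and to show that $\z(\wh\g)$ is maximal commutative \cite{ry}.

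In the super case, Segal--Sugawara vectors for $\gl_{m|n}$ were found in \cite{mr}, and the centre was determined for $\gl_{1|1}$, $\gl_{2|1}$ and $\gl_{m|1}$ in \cite{mm}, \cite{an} and \cite{afn}. Molev and Nurcombe \cite[Theorem~2.1]{mn} constructed Segal--Sugawara vectors $\Phi_2,\Phi_3,\dots$ for $\osp_{M|2n}$ and conjectured that they generate the centre for odd $M$. Riesen \cite{ri} gave another construction and proved an asymptotic form of the conjecture, while Wang and Xu \cite{wx} settled the case $M=1$, including \eqref{ff}. The Harish-Chandra images of the $\Phi_k$ were calculated by Molev, Nurcombe and Ragoucy \cite{mnr}. For even $M$, a further vector of Pfaffian type was constructed by Liu, Molev and Zhang \cite{lmz}.

We will prove \eqref{ff}, with both of its consequences, for all orthosymplectic Lie superalgebras. The difficulty lies in the right hand side. For a reductive Lie algebra, $\Ic$ is generated by $\Sr(\g)^{\g}$ as a differential algebra \cite{rt}, so that it is enough to lift the elements of $\Sr(\g)^{\g}$. The same description of $\Ic$ was conjectured for $\osp_{M|2n}$ in \cite[Conjecture~2.3]{mnr}, but it turns out to be false for all even $M\geqslant4$. A list of generators of $\z(\wh\g)$ would not settle the question either, because the relations between their symbols produce new elements of $\gr\z(\wh\g)$.

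Instead, we compare Hilbert series. In Sec.~\ref{sec:inv} we bound $\Ic$ from above by taking leading terms with respect to an ordering in which the orthogonal and symplectic variables alternate. The leading terms are controlled by a chain of complete intersections. In Sec.~\ref{sec:id} we identify the resulting $q$-series with the Hilbert series of an algebra of invariants of a symplectic or special orthogonal group. In Sec.~\ref{sec:lift} we embed that algebra into $\z(\wh\g)$, starting from the vectors $\Phi_k$. The main result is Theorem~\ref{thm:main}, and its consequences are Corollary~\ref{cor:chev} and Theorems~\ref{thm:compl} and~\ref{thm:max}.

\section{Segal--Sugawara vectors}

\subsection{Lie superalgebras}

From now on $\g=\osp_{M|2n}$ with $M,n\geqslant1$; the remaining cases are Lie algebras. Put $m=\lfloor M/2\rfloor$, and let $\ep=0$ for odd $M$ and $\ep=1$ for even $M$. We identify $\g$ with $\g^*$ by the form $\langle X,Y\rangle=\frac12\str XY$. Let $x_1,\dots,x_m$ and $y_1,\dots,y_n$ be the standard orthogonal and symplectic coordinates on the Cartan subalgebra $\h$.

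For a root $\al$, let $E_\al$ be a root vector and let $\di_\al$ be the derivative along $[E_\al,E_{-\al}]\in\h$. Up to sign, the isotropic roots are $\al=x_i\mp y_j$, and then $\di_\al$ is a nonzero multiple of $\di_{x_i}\pm\di_{y_j}$. By Sergeev's theorem \cite{s}, restriction to $\h$ identifies $\Sr(\g)^\g$ with the algebra of Weyl group invariant polynomials $f$ such that $\al$ divides $\di_\al f$ for all isotropic $\al$. In particular, for even $M$ there is an invariant $\pi$ of degree $\nu=m(2n+1)$ which restricts to
\[
x_1\dots x_m\,\Delta,\qquad \Delta=\prod_{i,j}(x_i^2-y_j^2).
\]
This is the {\em super Pfaffian}; see \cite{lmz} for a formula.

We will use the integers
\[
r=\min(2m,\,2n+\ep)\qquad\text{and}\qquad e=m+n-r.
\]
For $1\leqslant p\leqslant r$ set $b_p=p$ if $p$ is even and $b_p=2e+p+1$ if $p$ is odd, with one exception: for even $M$ the last number is halved, so that $b_r=m$.

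\subsection{Vacuum module}

Write $Y[j]=Yt^j$ for $Y\in\g$. The generator $Y[-s]$ of $\U(\g_-)$ or $\Sr(\g_-)$ has {\em degree} $1$ and {\em weight} $s$. Symbols are taken with respect to the degree, and $\ch$ denotes the Hilbert series in $q$ with respect to the weight. The derivation $\tau=-d/dt$ preserves $\z(\wh\g)$ and $\Ic$. We embed $\Sr(\g)^\g$ into $\Ic$ by $Y\mapsto Y[-1]$. Algebras of differential polynomials are indicated by braces; thus $\Pc=\CC\{x,y\}$ is the algebra $\Sr(t^{-1}\h[t^{-1}])$.

Combine the vectors $\Phi_k\in\z(\wh\g)$ of \cite[Theorem~2.1]{mn} into the pseudo-differential operator
\[
L=\sum_{k\geqslant0}(-1)^k\,\Phi_k\,\di^{\,2n-M+1-k},\qquad \di a=a\di+\tau(a),
\]
where $\Phi_0=1$, $\Phi_1=0$ and $\Phi_k$ has weight $k$. The Harish-Chandra homomorphism $\hc:\z(\wh\g)\to\Pc$ commutes with $\tau$, and its associated graded map is the restriction to $\h$. By \cite[Theorem~2.1]{mnr},
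\begin{multline}\label{hch}
\hc(L)=(\di-y_1)\dots(\di-y_n)\,(\di+x_1)^{-1}\dots(\di+x_m)^{-1}\,\di^{\,\ep}\\
\times(\di-x_m)^{-1}\dots(\di-x_1)^{-1}\,(\di+y_n)\dots(\di+y_1).
\end{multline}
To recover the form given there, replace $\di$ by $\lambda+\tau$, expand in $\lambda^{-1}$ and apply the result to $1$. For even $M$ one also uses
\begin{equation}\label{half}
2(\di+x)^{-1}\di\,(\di-x)^{-1}=(\di+x)^{-1}+(\di-x)^{-1}.
\end{equation}

Let $\U_\cri$ be the quotient of $\U(\wh\g)$ by the relation $K=-(M-2n-2)$. Its completion is
\[
\wt\U_\cri=\varprojlim V_\ell,\qquad V_\ell=\U_\cri/\U_\cri\,t^\ell\g[t],\qquad \ell\geqslant0.
\]
The Lie superalgebra $\g[t]$ acts on $V_\ell$ by commutators, and $V_0=V_\cri(\g)$. For $S\in\z(\wh\g)$, the coefficients of the vertex operator $Y(S,z)$ are central in $\wt\U_\cri$. They are called {\em Sugawara operators}.

\subsection{Main results}

Write $(a)_d=\prod_{i=0}^{d-1}(1-aq^i)$ for $0\leqslant d\leqslant\infty$, and set
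\begin{equation}\label{F}
\Fc(a_1,\dots,a_r)=\sum_{d_1,\dots,d_r\geqslant0}\frac{a_1^{d_1}\dots a_r^{d_r}}{(q)_{d_1}}\,\prod_{p=1}^{r-1}\frac{(q^{d_p})_{d_{p+1}}}{(q)_{d_{p+1}}},
\end{equation}
with $\Fc=1$ for $r=0$. Let $\Ic_{d,s}$ be the component of $\Ic$ of degree $d$ and weight $d+s$.

\begin{theorem}\label{thm:main}
For all $M,n\geqslant1$ we have $\gr\z(\wh\g)=\Ic$. Moreover,
\begin{equation}\label{hilb}
\sum_{d,s\geqslant0}\dim\Ic_{d,s}\,u^dq^s=\frac{\Fc(u^{b_1},\dots,u^{b_r})}{(u^2)_\infty(u^4)_\infty\dots(u^{2e})_\infty}.
\end{equation}
\end{theorem}

The first consequence decides \cite[Conjecture~2.3]{mnr}, where we understand $\Lambda_{M|2n}$ as the full image of $\Sr(\g)^\g$ in $\Sr(\h)$.

\begin{corollary}\label{cor:chev}
The differential algebra $\Ic$ is generated by $\Sr(\g)^\g$ if and only if $M$ is odd or $M=2$.
\end{corollary}

\begin{theorem}\label{thm:compl}
For every $\ell\geqslant0$, the space $V_\ell^{\g[t]}$ is spanned by the images of Sugawara operators. The centre of $\wt\U_\cri$ is the closure of the linear span of the Sugawara operators.
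\end{theorem}

In particular, every central element of the Takiff enveloping algebra $\U(\g[t]/t^\ell\g[t])\subset V_\ell$ is a linear combination of images of Sugawara operators. The next theorem strengthens \cite[Corollary~2.2]{mn}.

\begin{theorem}\label{thm:max}
The centraliser of $\Phi_2$ in $\U(\g_-)$ equals $\z(\wh\g)$. Hence $\z(\wh\g)$ is a maximal commutative subalgebra of $\U(\g_-)$.
\end{theorem}

The proofs also identify the vectors which lift the invariants. Set $\Lc=L$ if $r=2m$ and $\Lc=L^{-1}$ otherwise. Then $\Lc=\sum_i a_i\di^i$ has order $2e+\ep$. Introduce the elements
\[
\Gamma_{ij}=(-1)^j\sum_{l=0}^i\binom il\,\tau^{i-l}a_{-j-l-1}\in\z(\wh\g),\qquad i,j\geqslant0.
\]

\begin{proposition}\label{prop:gen}
For odd $M$, the differential algebra $\z(\wh\g)$ is generated by $\Phi_2,\Phi_4,\dots$. For even $M$, it is generated by $\Phi_2,\Phi_4,\dots$ together with vectors $S_I$, labelled by the $r$-element subsets $I$ of $\ZZ_{\geqslant0}$, which satisfy
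\[
S_IS_J=\det[\Gamma_{ij}]_{i\in I,\,j\in J}.
\]
\end{proposition}

Thus \cite[Conjecture~2.3]{mn} holds. The Sugawara operators of these generators topologically generate the centre of $\wt\U_\cri$, since $Y(ST,z)=Y(S,z)Y(T,z)$ for $S,T\in\z(\wh\g)$. All five statements are proved in Sec.~\ref{subsec:proofs}.

\section{Classical invariants}\label{sec:inv}

In this section we show that the right hand side of \eqref{hilb} is an upper bound for the left hand side. Inequalities between series are understood coefficientwise.

\subsection{Chevalley projection}

We regard $\Sr(\g_-)$ as the algebra of polynomial functions of $X(t)=\sum_{s\geqslant0}X_st^s\in\g[[t]]$, so that $Y[-s-1]=\langle Y,X_s\rangle$. Let $\bar f\in\Pc$ denote the restriction of $f$ to $\h[[t]]$.

For a rational function $g$ on $\h$, set $g_s=\tau^sg/s!\in\Frac\Pc$. These are the Taylor coefficients of $g$ along an arc; we put $g_s=0$ for $s<0$. A rational vector field $\eta$ on $\h$ defines derivations $\eta[j]$ of $\Frac\Pc$ for $j\geqslant0$, by $\eta[j]\,g_s=(\eta g)_{s-j}$. They satisfy
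\begin{equation}\label{module}
(g\eta)[j]=\sum_{s\geqslant0}g_s\,\eta[j+s],
\end{equation}
and the sum is finite on each element. The second part of the next lemma is an orthosymplectic version of the cancellation property in \cite[Sec.~3.1]{mm}.

\begin{lemma}\label{lem:chev}
The map $f\mapsto\bar f$ is injective on $\Ic$. If $f\in\Ic$, then $(\al^{-1}\di_\al)[j]\,\bar f\in\Pc$ for all roots $\al$ and all $j\geqslant0$.
\end{lemma}

\begin{proof}
Let $X_{\al,s}$ be the coefficient of $E_\al$ in $X_s$. Write $f=\sum_k f^{(k)}$, where $f^{(k)}$ has degree $k$ in these variables. Then $f^{(0)}=\bar f$, and $f^{(1)}=0$ by $\h$-invariance. The operator $E_\al[j]$ has components of degrees $-1,0,1$ in this grading. Up to signs, the first and the last are
\[
\sum_s\al_s\,\frac{\di}{\di X_{\al,j+s}}\qquad\text{and}\qquad\sum_sX_{-\al,s}\,\di_\al[j+s].
\]
The first of these operators annihilates the lowest nonzero component of $f$ for all $\al$ and $j$. By descending induction on $j$, this component is independent of all the $X_{\al,j}$, and so it is $f^{(0)}$. This proves injectivity.

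Now take the coefficient of $X_{-\al,0}$ in the degree one component of the equation $E_\al[j]f=0$. We get $\di_\al[j]\bar f=\sum_s\al_s\,c_{j+s}$, where $c_i\in\Pc$ is, up to a fixed sign, the coefficient of $X_{\al,i}X_{-\al,0}$ in $f^{(2)}$. Hence $(\al^{-1}\di_\al)[j]\bar f=c_j$ by \eqref{module}.
\end{proof}

It follows that $\hc$ is injective, so that $\z(\wh\g)$ is a purely even integral domain.

\subsection{Leading terms}

List the squares $x_i^2$ and $y_j^2$ as $z_{1-e},\dots,z_r$ in such a way that
\begin{itemize}
\item the $z_k$ with $k\leqslant1$ are all of the same type ($x$ or $y$);
\item the types of $z_1,\dots,z_r$ alternate;
\item $z_r$ is of type $x$ if $M$ is even.
\end{itemize}
This is possible by the definition of $r$ and $e$. Put $\varsigma_k=1$ or $-1$ according as $z_k$ is of type $x$ or $y$. If $z_k$ is the $i$-th variable of its type, let $w_k$ be the $i$-th elementary symmetric polynomial in all the $z_l$ of that type. For even $M$ we replace $w_r$ by its square root $x_1\dots x_m$. The degree of $w_k$ is $2(k+e)$ for $k\leqslant0$, and $b_k$ for $k\geqslant1$.

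The $w_k$ are the basic invariants of the Weyl group of $\g_{\bar0}$. For a reductive Lie algebra, the classical invariants are the differential polynomials in the basic invariants; see \cite{rt} or \cite[Sec.~3.4]{f}. By restricting first to $\g_{\bar0}[[t]]$, we find that $\bar f\in\CC\{w\}$ for $f\in\Ic$.

Grade $\Pc$ by the multidegree in the $m+n$ coordinates, counting the derivatives of a coordinate together with the coordinate itself. Order the multidegrees lexicographically, with $z_{1-e}>\dots>z_r$. The {\em leading term} of a nonzero element is its component of the highest multidegree. Leading terms are multiplicative, and so they are defined on $\Frac\Pc$.

The leading term $v_k$ of $w_k$ is the product of the $z_l$ with $l\leqslant k$ and $\varsigma_l=\varsigma_k$, except that $v_r=w_r$ for even $M$. The multidegrees of the $v_k$ are linearly independent. Hence the $v_k$ are differentially independent, and the leading term of an element of $\CC\{w\}$ is obtained from one of its multihomogeneous components by the substitution $w\mapsto v$. Set
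\[
\Ec_p=\sum_{l=p+1}^r\theta_l\,v_l\frac{\di}{\di v_l},\qquad 1\leqslant p<r,
\]
where $\theta_l=1$, except that $\theta_r=1/2$ for even $M$.

\begin{proposition}\label{prop:lead}
Let $f\in\Ic$ be nonzero and let $g$ be the leading term of $\bar f$. Then
\begin{equation}\label{cond}
(v_p^{-1}\Ec_p)[j]\,g\in\CC\{v\}\qquad\text{for}\quad 1\leqslant p<r\quad\text{and}\quad j\geqslant0.
\end{equation}
\end{proposition}

\begin{proof}
Consider the vector field
\[
\eta=\sum_k\kappa_k\,z_k\frac{\di}{\di z_k},\qquad \kappa_k=\frac{\varsigma_k\,z_k^{r-p-1}}{\prod_{l\ne k}(z_k-z_l)}.
\]
We first show that $\eta[j]\bar f\in\CC\{w\}$. The function $\Delta\,\eta(w_k)$ is invariant under the Weyl group, and it has at most simple poles, all on reflection hyperplanes. It is therefore a polynomial in $w$. Hence $\eta[j]\bar f=F/\Delta^i$ with $F\in\CC\{w\}$ and $i\geqslant0$.

Let $\al=x_a\mp y_b$. Just two summands of $\eta$ are singular along $\al=0$, and they have opposite signs $\varsigma_k$. The restriction of $\al\eta$ to this hyperplane is thus proportional to $\di_{x_a}\pm\di_{y_b}$. So $\eta=c\,\al^{-1}\di_\al+\eta'$, where the function $c$ and the field $\eta'$ have no pole along $\al=0$. By Lemma~\ref{lem:chev} and \eqref{module}, neither does $\eta[j]\bar f$. If $i>0$, then $F$ must vanish on all arcs whose initial point satisfies $\Delta=0$. The map from $\h$ to the space with coordinates $w$ is \'etale at the generic points of $\Delta=0$, and $\Delta$ is square-free. Therefore $\Delta$ divides $F$ in $\CC\{w\}$, and we can reduce $i$ to zero.

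The leading term of $\kappa_k$ is
\[
(-1)^{k+e-1}\varsigma_k\,z_k^{k-p-1}\prod_{l<k}z_l^{-1}.
\]
These monomials coincide for $k=p$ and $k=p+1$, since $\varsigma_{p+1}=-\varsigma_p$, and the others have strictly smaller multidegrees. By \eqref{module}, the element $\eta^\circ[j]\,g$, where
\[
\eta^\circ=\prod_{l\leqslant p}z_l^{-1}\cdot\Big(z_p\frac{\di}{\di z_p}+z_{p+1}\frac{\di}{\di z_{p+1}}\Big)=\prod_{l\leqslant p}z_l^{-1}\cdot\Big(v_p\frac{\di}{\di v_p}+\Ec_p\Big),
\]
is either zero or, up to sign, the leading term of $\eta[j]\bar f$. In both cases it belongs to $\CC\{v\}$. Finally, $\prod_{l\leqslant p}z_l$ equals $v_1$ for $p=1$ and $v_{p-1}v_p$ for $p>1$. So $v_p^{-1}\Ec_p$ is a $\CC[v]$-linear combination of $\eta^\circ$ and $\di/\di v_p$, and \eqref{cond} follows from \eqref{module}.
\end{proof}

\subsection{Upper bound}

To count the solutions of \eqref{cond}, we pass to a dual space of symmetric polynomials, in the spirit of \cite{fs}.

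\begin{proposition}\label{prop:bound}
Consider the elements $g\in\CC\{v_1,\dots,v_r\}$ which have degree $d_p$ in $v_p$ for each $p$ and satisfy \eqref{cond}. Graded by the number of derivatives, they form a space whose Hilbert series does not exceed the coefficient of $a_1^{d_1}\dots a_r^{d_r}$ in \eqref{F}.
\end{proposition}

\begin{proof}
The span $N_p$ of the Taylor coefficients $v_{p,s}$ is the graded dual of $\CC[T]$, with $Tv_{p,s}=v_{p,s-1}$. Therefore $\bigotimes_p\Sr^{d_p}N_p$ is the graded dual of the ring $B$ of polynomials in variables $T_{p,1},\dots,T_{p,d_p}$, $1\leqslant p\leqslant r$, which are symmetric in each of the $r$ groups. The operator $\Ec_p[j]$ is the action of $\sum_{l>p}\theta_l\sum_aT_{l,a}^j\in B$. Set
\[
\sigma_p(T)=\prod_{a=1}^{d_p}(T-T_{p,a})\qquad\text{and}\qquad R_{p,j}=\sum_{l>p}\theta_l\sum_{a=1}^{d_l}T_{l,a}^j\,\sigma_p(T_{l,a}).
\]

We claim that \eqref{cond} implies $R_{p,j}\,g=0$. Denote the element in \eqref{cond} by $c_j$; it has degree $d_p-1$ in $v_p$. By \eqref{module} we have $\Ec_p[j]g=\sum_sv_{p,s}c_{j+s}$. If $d_p=0$, then all the $c_j$ vanish and the claim is clear. Otherwise, $\Ec_p[j]g$ is the image of $T_{p,1}^j\sum_sv_{p,s}\otimes c_s$ under the multiplication map $N_p\otimes\Sr^{d_p-1}N_p\to\Sr^{d_p}N_p$. This map is $B$-linear. So $R_{p,j}\,g$ is the image of $T_{p,1}^j\sigma_p(T_{p,1})\sum_sv_{p,s}\otimes c_s$, which is zero.

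Thus our space embeds into the graded dual of the quotient of $B$ by the elements $R_{p,j}$ with $1\leqslant p<r$ and $0\leqslant j<d_{p+1}$. If $d_p=0<d_{p+1}$ for some $p$, then $R_{p,0}$ is a positive constant and the quotient is zero. Otherwise these elements have positive degrees $d_p+j$.

At a common zero of these elements, every $T_{l,a}$ with $l>p$ is a root of $\sigma_p$. Indeed, by descending induction on $p$, these $T_{l,a}$ take at most $d_{p+1}$ distinct values. Since the $\theta_l$ are positive, the equations $R_{p,j}=0$ form a nonsingular Vandermonde system for the corresponding values of $\sigma_p$. Hence the $R_{p,j}$ and the $d_1$ non-leading coefficients of $\sigma_1$ vanish simultaneously only at the origin. Their number is the dimension of the polynomial ring $B$, so they form a regular sequence. The Hilbert series of the quotient is therefore
\[
\prod_{p=1}^{r}\frac1{(q)_{d_p}}\ \prod_{p=1}^{r-1}(q^{d_p})_{d_{p+1}},
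\]
as required.
\end{proof}

The conditions \eqref{cond} do not involve $v_{1-e},\dots,v_0$. Passing to leading terms preserves dimensions, so we obtain the following.

\begin{corollary}\label{cor:upper}
The left hand side of \eqref{hilb} does not exceed the right hand side.
\end{corollary}

\section{A $q$-series identity}\label{sec:id}

For $H={\rm Sp}_r$ or ${\rm SO}_r$, let $\chi_H(\ze)$ be the Hilbert series of $\CC\{\ga_1,\dots,\ga_r\}^H$, where $\ze$ counts the degree and $q$ the number of derivatives. By the Molien--Weyl formula, $\chi_H(\ze)$ is the average of $\prod_{s\geqslant0}\det(1-\ze q^sh)^{-1}$ over a maximal compact subgroup. Put $c_{2k}=q^{2k}$ and $c_{2k+1}=\ze^2q^{2k}$.

\begin{proposition}\label{prop:id}
For $k\geqslant1$ we have
\begin{align}
\chi_{{\rm Sp}_{2k}}(\ze q^{-1/2})&=\Fc(c_1,\dots,c_{2k}),\label{idsp}\\
\chi_{{\rm SO}_{2k}}(\ze)&=\Fc(c_1,\dots,c_{2k-1},q^k),\label{ideven}\\
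\chi_{{\rm SO}_{2k+1}}(\ze)&=\Fc(c_1,\dots,c_{2k},\ze q^k).\label{idodd}
\end{align}
\end{proposition}

We may take $0<q<1$ and a small $\ze\ne0$; the series \eqref{F} converges for $|a_p|<1$. Write $A\sim B$ if $A=c\,\ze^lB$, where $c\ne0$ and $l\in\ZZ$ depend neither on $\ze$ nor on the variables $h$ and $a$ used below. All six series in the proposition equal $1$ at $\ze=0$. So it is enough to prove the identities up to $\sim$, and we will express both sides by the same determinants.

\subsection{Determinant formulas}

Consider the Laurent expansion on the unit circle
\[
\om_\ze(h)=\frac1{(\ze h)_\infty(\ze/h)_\infty}=\sum_{a\in\ZZ}f_a(\ze)\,h^a,\qquad f_{-a}=f_a,
\]
and set $[a]=q^{-a/2}-q^{a/2}$. With $\xi=\ze q^{-1/2}$ we have $\om_\ze(q^{\pm1/2}h)=(1-\xi h^{\pm1})\,\om_\xi(h)$. This gives
\begin{gather}
\sum_{a\in\ZZ}[a]\,f_a(\ze)\,h^a=\xi\,(h-h^{-1})\,\om_\xi(h),\label{aw}\\
(1-q^a)f_a=\ze\,(f_{a-1}-q^af_{a+1}).\label{three}
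\end{gather}
We will also need the formula
\begin{equation}\label{gauss}
\sum_{a\in\ZZ}(-h)^aq^{a^2/2}\,[a]\,f_a(\ze)=\frac{\ze\,(h^{-1}-h)}{(\ze^2)_\infty\,\om_{q\ze}(h)}.
\end{equation}
To verify it, omit the factor $[a]$ first. By Euler's expansions and the $q$-binomial theorem, the sum becomes
\[
\sum_{i,j\geqslant0}\frac{\ze^{i+j}(-h)^{i-j}q^{(i-j)^2/2}}{(q)_i(q)_j}
=(\ze q^{1/2}h)_\infty\sum_{j\geqslant0}\frac{(q^{1/2}\ze^{-1}h^{-1})_j}{(q)_j}\,\ze^{2j}
=\frac{(\ze q^{1/2}h)_\infty(\ze q^{1/2}/h)_\infty}{(\ze^2)_\infty}.
\]
The difference of its values at $q^{-1/2}h$ and $q^{1/2}h$ is \eqref{gauss}.

For functions $g_1,\dots,g_k$ of $\ze$, set $\W[g_1,\dots,g_k]=\det[g_i(\ze q^{j-1})]_{i,j=1}^k$.

\begin{lemma}\label{lem:det}
We have
\begin{gather*}
\chi_{{\rm Sp}_{2k}}(\xi)\sim\W[f_1,\dots,f_k],\qquad \chi_{{\rm SO}_{2k}}(\ze)\sim\W[f_0,\dots,f_{k-1}],\\
(\ze)_\infty\,\chi_{{\rm SO}_{2k+1}}(\ze)\sim\W[f_0-f_1,\dots,f_{k-1}-f_k].
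\end{gather*}
\end{lemma}

\begin{proof}
By the Weyl integration formula and Andr\'eief's identity, each left hand side is a constant multiple of the determinant of the constant terms of $(h+h^{-1})^{i+j}\mu(h)$, $0\leqslant i,j<k$. Here $\mu$ is $(h-h^{-1})^2\om_\xi$, $\om_\ze$ and $(2-h-h^{-1})\,\om_\ze$, respectively. The ratio
\begin{equation}\label{ratio}
\om_{\ze q^j}(h)/\om_\ze(h)=(\ze h)_j(\ze/h)_j
\end{equation}
is a polynomial in $h+h^{-1}$ of degree $j$, with leading coefficient $\sim1$. So we may replace $(h+h^{-1})^j\om_\ze$ by $\om_{\ze q^j}$, and likewise for $\xi$. Triangular row operations then give the formulas, with the use of \eqref{aw} in the symplectic case.
\end{proof}

In particular, $\W[f_1,\dots,f_k]\ne0$ for small $\ze\ne0$.

\subsection{Recurrence relation}

Set $\Psi_p(y)=(y)_\infty\,\Fc(c_1,\dots,c_{p-1},y)$, so that $\Psi_1=1$. In the series for $\Psi_{p+1}$, the summation over the last index, together with the factor $(y)_\infty$, gives $(yq^{d_p})_\infty$. By expanding this product we get
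\begin{equation}\label{rec}
\Psi_{p+1}(y)=\sum_{l\geqslant0}\frac{(-y)^l\,q^{l(l-1)/2}}{(q)_l\,(c_pq^l)_\infty}\,\Psi_p(c_pq^l).
\end{equation}
Thus all the $\Psi_p$ are entire functions.

\begin{lemma}\label{lem:rec}
For $k\geqslant0$ and $a\in\ZZ$ we have
\begin{equation}\label{even}
(\ze q^k)^a\,\Psi_{2k+2}(q^{k+1+a})\prod_{0<|j|\leqslant k}[a-j]\sim\W[f_1,\dots,f_k,f_a],
\end{equation}
and for $k\geqslant1$ we have
\begin{equation}\label{odd}
h^k\,\Psi_{2k+1}(\ze q^kh)\sim\sum_{a\geqslant1}(-h)^aq^{a^2/2}\,[a]\,\W[f_1,\dots,f_{k-1},f_a].
\end{equation}
\end{lemma}

\begin{proof}
Introduce the function
\[
\Omega(h)=h^k\,\Psi_{2k+1}(\ze q^kh)\,\om_{\ze q^k}(h)=\sum_{a\in\ZZ}\Omega_ah^a,\qquad |h|=1.
\]
We compute $\Omega_{-a}$ as the sum of the residues of $h^{a-1}\Omega(h)$ at the points $h=\ze q^{k+l}$, $l\geqslant0$. This is legitimate because $\om_{\ze q^k}=O(q^{l^2/2})$ on the circles $|h|=|\ze|q^{k+l+1/2}$. The residue of $h^{-1}/(\ze q^k/h)_\infty$ is $(-1)^lq^{l(l+1)/2}/((q)_l(q)_\infty)$, so \eqref{rec} gives
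\begin{equation}\label{res}
\Omega_{-a}=(\ze q^k)^{a+k}\,\Psi_{2k+2}(q^{k+1+a})/(q)_\infty.
\end{equation}
For $k=0$ this is \eqref{even}.

Now let $k\geqslant1$ and assume \eqref{even} for $k-1$. Substitute it into \eqref{rec} with $p=2k$ and $a=k+l$, using
\[
\frac{(q)_\infty}{(q)_l\,(q^{2k+l})_\infty}=q^{(k-1/2)a}\prod_{|j|<k}[a-j].
\]
The result is \eqref{odd}, whose terms with $a<k$ vanish. In particular,
\begin{equation}\label{zero}
\Psi_{2k+1}(0)\sim\W[f_1,\dots,f_k].
\end{equation}

By \eqref{odd} and \eqref{gauss}, the difference $\Omega(h)-\Omega(h^{-1})$ is a linear combination of the functions $(h-h^{-1})\,\om_{\ze q^k}/\om_{\ze q^j}$ with $1\leqslant j\leqslant k$. These are Laurent polynomials with exponents between $-k$ and $k$. Hence $\Omega_a=\Omega_{-a}$ for $|a|>k$, and the function
\[
\Omega'(h)=\sum_{a\in\ZZ}\Omega_ah^a\prod_{0<|j|\leqslant k}[a-j]
\]
is invariant under $h\mapsto h^{-1}$. It is a linear combination of the functions $\Omega(q^ih)$ with $|i|\leqslant k$. The coefficients depend only on $q$, and the one with $i=-k$ is nonzero. We have
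\[
\Omega(q^ih)/\om_\ze(h)=(q^ih)^k\,\Psi_{2k+1}(\ze q^{k+i}h)\,(\ze h)_{k+i}\,(\ze/h)_{k-i}.
\]
So $\Omega'/\om_\ze$ is holomorphic on $\CC^*$, with a pole of order at most $k$ at $0$, and the coefficient of $h^{-k}$ is $\sim\Psi_{2k+1}(0)$. By the symmetry, it is a polynomial in $h+h^{-1}$ of degree at most $k$. Now \eqref{ratio} and \eqref{zero} give
\[
\Omega'=\sum_{j=0}^k\lambda_j\,\om_{\ze q^j},\qquad\lambda_k\sim\W[f_1,\dots,f_k].
\]
The coefficients of $h,\dots,h^k$ in $\Omega'$ vanish. By Cramer's rule, $\Omega'\sim\sum_a\W[f_1,\dots,f_k,f_a]\,h^a$. Together with \eqref{res}, this proves \eqref{even}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:id}]
We compare with Lemma~\ref{lem:det}. Identity \eqref{idsp} follows from \eqref{zero}, and \eqref{ideven} follows from \eqref{even} with $a=0$. For \eqref{idodd}, put $h=1$ in \eqref{odd}:
\[
\Psi_{2k+1}(\ze q^k)\sim\W[f_1,\dots,f_{k-1},g],\qquad g=\sum_{a\geqslant1}(-1)^aq^{a(a-1)/2}(1-q^a)f_a.
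\]
Relation \eqref{three} gives $g=\ze(g-f_0+f_1)$, and so
\[
(\ze^{-1}-1)\,g=f_1-f_0,\qquad(\ze^{-1}-1)(1-q^a)f_a=(f_{a-1}-f_a)+q^a(f_a-f_{a+1}).
\]
Multiply every argument of $\W$ by $\ze^{-1}-1$. We obtain
\[
(\ze)_k\,\Psi_{2k+1}(\ze q^k)\sim\W[f_0-f_1,\dots,f_{k-1}-f_k],
\]
and the left hand side equals $(\ze)_\infty\,\Fc(c_1,\dots,c_{2k},\ze q^k)$.
\end{proof}

\section{Lifting of invariants}\label{sec:lift}

Equip $\CC^r$ with a nondegenerate form $[g_{ab}]$, which is skew-symmetric for odd $M$ and is given by the identity matrix for even $M$. In the first case set $H=H'={\rm Sp}_r$, and in the second set $H={\rm SO}_r$ and $H'={\rm O}_r$. These groups act on the variables $\ga_a$ of the algebra
\[
\Rc=\CC\{p_1,\dots,p_e,\ga_1,\dots,\ga_r\},
\]
where $p_i$ has weight $2i$ and $\ga_a$ has weight $e+(1+\ep)/2$. Proposition~\ref{prop:id} with $\ze=q^{e+1}$ shows that
\begin{equation}\label{chR}
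\ch\Rc^H=\frac{\Fc(q^{b_1},\dots,q^{b_r})}{(q^2)_\infty\dots(q^{2e})_\infty}.
\end{equation}
It remains to embed $\Rc^H$ into $\z(\wh\g)$.

\subsection{Pseudo-differential operators}

Let $\Ac\subset\z(\wh\g)$ be the differential algebra generated by the $\Phi_k$, or equivalently by the coefficients of $\Lc$. By \eqref{hch}, the formal adjoint of $L$ is $L^*=(-1)^\ep L$. This relation expresses each $\Phi_{2k+1}$ through derivatives of the preceding vectors, so $\Ac$ is generated by the $\Phi_{2k}$. We compare $\Lc$ with the operator
\[
\Mc=\di^{2e+\ep}+\sum_{i=1}^e\big(p_i\,\di^{2e+\ep-2i}+\di^{2e+\ep-2i}\,p_i\big)+\sum_{a,b=1}^rg_{ab}\,\ga_a\,\di^{-1}\ga_b.
\]
Operators of this shape are familiar from the constrained KP hierarchy \cite{d}. For the role of pseudo-differential operators in the case of $\gl_{m|1}$, see \cite{afn}.

\begin{proposition}\label{prop:A}
Matching the coefficients of $\Mc$ and $\Lc$ defines a weight-preserving isomorphism of differential algebras $\Rc^{H'}\to\Ac$. It sends $\sum_{a,b}g_{ab}\,\ga_a^{(i)}\ga_b^{(j)}$ to $\Gamma_{ij}$.
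\end{proposition}

\begin{proof}
The coefficient of $\di^{-j-1}$ in $\Mc$ is $(-1)^j\sum g_{ab}\ga_a\ga_b^{(j)}$. By the Leibniz rule, the formula for $\Gamma_{ij}$ applied to $\Mc$ gives $\sum g_{ab}\ga_a^{(i)}\ga_b^{(j)}$. The first fundamental theorem of invariant theory now shows that the coefficients of $\Mc$ generate $\Rc^{H'}$. So we need to show that the coefficients of $\Mc$ and $\hc(\Lc)$ satisfy the same differential relations. We will specialise the variables to elements of $\CC[[t]]$ and prove two statements, which together imply this:
\begin{itemize}
\item[(a)] every specialisation of $\hc(\Lc)$ is a specialisation of $\Mc$;
\item[(b)] every specialisation of $\Mc$ for which the Wronskian of the $\ga_a$ is nonzero at $t=0$ is a specialisation of $\hc(\Lc)$.
\end{itemize}

To an operator $A=\sum_i A_i(t)\di^i$ assign its kernel
\[
\Kc_A(t,t')=\sum_{j\geqslant0}A_{-j-1}(t)\,(t-t')^j/j!.
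\]
It vanishes exactly when $A$ is a differential operator, and the kernel of $\phi\,\di^{-1}\psi$ is $\phi(t)\psi(t')$. We have $\Kc_{A^*}(t,t')=-\Kc_A(t',t)$. If $D_1$ and $D_2$ are differential operators, then $\Kc_{D_1AD_2}$ is obtained from $\Kc_A$ by applying $D_1$ in $t$ and $D_2^*$ in $t'$. Let $U_A\subset\CC[[t]]$ be the span of the coefficients of the powers of $t'$ in $\Kc_A$.

Left multiplication of $A$ by $\di+c$ does not increase $\dim U_A$, while left multiplication by $(\di+c)^{-1}$ increases it by at most $1$. By \eqref{hch}, the operator $\hc(\Lc)$ has $r$ inverse factors. Hence the kernel of any specialisation has rank at most $r$. It is skew-symmetric for $\ep=0$ and symmetric for $\ep=1$, so it has the form $\sum g_{ab}\ga_a(t)\ga_b(t')$. The differential part is self-adjoint or skew-adjoint accordingly, and (a) follows.

For (b), call a monic operator $A$ {\em regular of type} $(k,l)$ if it has order $l-k$, and $U_A$ has dimension $k$ with Wronskian nonzero at $0$. In this case $A=D_1^{-1}D_2$, where $D_1,D_2$ are monic differential operators of orders $k,l$, and $\ker D_1=U_A$. For any monic $D_1$, the kernel of $D_1^{-1}$ is the Cauchy function of $D_1$, a nondegenerate tensor in $\ker D_1\otimes\ker D_1^*$. So a fraction $D_1^{-1}D_2$ of monic operators of orders $k,l$ is regular of type $(k,l)$ if and only if $\ker D_1^*\cap\ker D_2^*=0$. Consequently, the inverse of a regular operator of type $(k,l)$ is regular of type $(l,k)$.

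Suppose that $A^*=(-1)^\ep A$ and $A$ is regular of type $(k,l)$ with $k\geqslant2+\ep$. The tensor $\Kc_A$ defines a nondegenerate form on $U_A$, whose isotropic cone is irreducible and spans $U_A$. So there is an isotropic $\phi\in U_A$ such that $\phi(0)\ne0$ and $\phi$ is not orthogonal to the line $U_A\cap t^{k-1}\CC[[t]]$. Then the Wronskian of $\phi^\perp$ is nonzero at $0$. Set
\[
c=\phi'/\phi\qquad\text{and}\qquad A'=(\di-c)\,A\,(\di+c).
\]
Since $\di-c$ annihilates $\phi$, we have $U_{A'}=(\di-c)\phi^\perp$. The Wronskian of this space is that of $\phi^\perp$ divided by $\phi$. Thus $A'$ is regular of type $(k-2,l)$, and $A'^*=(-1)^\ep A'$.

A specialisation of $\Mc$ as in (b) is regular of type $(r,r+2e+\ep)$. Let $A$ be its inverse if $\Lc=L$, and the specialisation itself otherwise. Then $A$ has type $(2n+\ep,2m)$. Apply the above reduction $n$ times, invert, and apply it $m-\ep$ more times. For $\ep=0$ we arrive at the operator $1$. For $\ep=1$ we arrive at an operator of type $(2,1)$. Its kernel is $\frac12(\phi(t)\psi(t')+\psi(t)\phi(t'))$, where $\phi\psi=1$ because the operator is monic of order $-1$. By \eqref{half}, it equals $(\di+x)^{-1}\di(\di-x)^{-1}$ with $x=\phi'/\phi$. Reversing the steps, we obtain a factorisation of $A^{-1}$ of the form \eqref{hch}.
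\end{proof}

\subsection{Pfaffian-type vectors}

Here $M$ is even. The algebra $\Rc^H$ is generated by $\Rc^{H'}$ and the determinants $D_I=\det[\ga_a^{(i)}]_{1\leqslant a\leqslant r,\,i\in I}$. Let $D$ be the Wronskian, which corresponds to $I=\{0,\dots,r-1\}$. Its weight is $r(e+1)+r(r-1)/2=\nu$.

\begin{proposition}\label{prop:pf}
The isomorphism of Proposition~\ref{prop:A} extends to a weight-preserving embedding of differential algebras $\Rc^H\to\z(\wh\g)$.
\end{proposition}

\begin{proof}
Let $G=\det[\Gamma_{ij}]_{i,j=0}^{r-1}$ and $G'$ be the images of $D^2$ and $(\tau D)^2$ in $\Ac$, so that
\begin{equation}\label{GG}
(\tau G)^2=4GG'.
\end{equation}
The component of degree $2\nu$ in $\hc(G)$ is its value on constant $x_i$ and $y_j$. Up to sign, this is the Hankel determinant of the rational function $\hc(\Lc)$ of $\di$. It therefore equals, up to sign, the resultant of $u\prod_j(u^2-y_j^2)$ and $\prod_i(u^2-x_i^2)$, that is, $(x_1\dots x_m\Delta)^2$. By Lemma~\ref{lem:chev}, we can rescale $\pi$ so that the symbol of $G$ is $\pi^2$.

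Set $\pi'=\tau\pi$. Modulo the odd variables, $\pi$ is square-free, because it is homogeneous and its restriction to $\h$ is square-free. So the reductions of $\pi$ and $\pi'$ are nonzero and coprime. By filtering with the powers of the ideal generated by the odd variables, we find that $\pi$ and $\pi'$ are not zero divisors, and
\begin{equation}\label{reg}
\pi'a\in\pi\,\Sr(\g_-)\quad\text{implies}\quad a\in\pi\,\Sr(\g_-).
\end{equation}
Also, by \eqref{GG}, the symbol of $G'$ is $\pi'^2$. We now proceed in three steps.

\smallskip
\noindent{\bf Step 1:} {\em $G$ has a square root in $\U(\g_-)$.}
Among the even elements $S$ of weight $\nu$ with symbol $\pi$, choose one for which $A=S^2-G$ has the least degree. Suppose that $A\ne0$, with degree $d<2\nu$ and symbol $a$. Set $S'=\tau S$ and $C=[S,S']$, and work modulo the elements of degree less than $2\nu+d$. We have
\[
0=[G,\tau G]\equiv[S^2,SS'+S'S]=S^2C+2SCS+CS^2,
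\]
so $C$ has degree less than $d$. Now \eqref{GG} gives
\[
S^2(S'^2-G')\equiv SS'\,\tau A-AG'.
\]
Taking symbols, we see that $\pi\pi'\tau a-\pi'^2a$ is divisible by $\pi^2$. By \eqref{reg}, $a=2\pi c$ for some $c$ of degree $d-\nu<\nu$. Subtracting a lift of $c$ from $S$ lowers the degree of $A$, which is a contradiction. Thus $S^2=G$.

\smallskip
\noindent{\bf Step 2:} {\em $S$ is a Segal--Sugawara vector.}
Use a dot for the action on the vacuum module. Suppose that $\g[t]\cdot S\ne0$, and choose a homogeneous $Y\in\g[t]$ for which $Y\cdot S$ has the largest degree $d$. By the Poincar\'e--Birkhoff--Witt theorem, in $\U_\cri$ we have
\[
YS=SY+(Y\cdot S)+\sum_iA_iB_i,
\]
where the $A_i\in\U(\g_-)$ have degrees less than $\nu$, and the $B_i$ are nonconstant monomials in $\g[t]$. Apply both sides to the vector $S$. The left hand side gives $Y\cdot G=0$. Each $B_i\cdot S$ has degree at most $d$, so the right hand side has symbol $2\pi$ times the symbol of $Y\cdot S$. This is a contradiction.

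\smallskip
\noindent{\bf Step 3:} {\em The remaining determinants.}
Since $D$ is not $H'$-invariant, it generates a quadratic extension of $\Frac\Rc^{H'}$, and this extension contains $\Rc^H$. The assignment $D\mapsto S$ embeds it into $\Frac\z(\wh\g)$, compatibly with $\tau$ and the weights. Let $S_I$ be the image of $D_I$. Then $A=S_IS$ and $B=S_IS'$ belong to $\Ac$, and $AS'=BS$.

For any $A,B\in\U(\g_-)$, the relation $AS'=BS$ implies $A\in\U(\g_-)S$. Indeed, by \eqref{reg} there is an element $C$ such that $A-CS$ has smaller degree than $A$. Since $S$ and $S'$ commute, the pair $A-CS$, $B-CS'$ satisfies the same relation, and induction applies. Hence $S_IS=CS$ for some $C\in\U(\g_-)$. Right multiplication by $S$ is an injective $\wh\g$-endomorphism of the vacuum module. Therefore $C\in\z(\wh\g)$ and $S_I=C$.
\end{proof}

Up to a scalar, $S$ has the same symbol as the Pfaffian-type vector of \cite[Theorem~4.1]{lmz}, where the existence of such a vector was first proved. We constructed it in a different way because we need the relation $S^2=G$.

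\subsection{Proofs of the main results}\label{subsec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Proposition~\ref{prop:gen}]
We have
\[
\ch\Rc^H\leqslant\ch\z(\wh\g)\leqslant\ch\Ic\leqslant\ch\Rc^H.
\]
The first inequality comes from Propositions~\ref{prop:A} and~\ref{prop:pf}, the second from $\gr\z(\wh\g)\subset\Ic$, and the third from Corollary~\ref{cor:upper} with $u=q$ and \eqref{chR}. Hence $\gr\z(\wh\g)=\Ic$ and $\z(\wh\g)\cong\Rc^H$. The latter gives Proposition~\ref{prop:gen}. Moreover, the leading terms of the invariants must attain the bound of Proposition~\ref{prop:bound} in every multidegree, which proves \eqref{hilb}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chev}]
Let $\Ic'\subset\Ic$ be the differential algebra generated by $\Sr(\g)^\g$. We identify both algebras with their images in $\Pc$.

Suppose that $M\geqslant4$ is even, so that $r\geqslant3$. The reflection $x_m\mapsto-x_m$ comes from ${\rm O}_M$ and acts on $\Ic$. The anti-invariant elements contribute the terms of \eqref{hilb} with odd $d_r$. In such a nonzero term all the $d_p$ are positive, and $\sum_pb_p=\nu$. Apart from $w_r$, the basic invariants of degree $2$ are $w_{1-e}$ and $w_2$. So the anti-invariant elements of degree $\nu+2$ have the Hilbert series
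\[
\frac1{(1-q)^2}+\frac{1+q}{1-q}=2+4q+\dots.
\]
On the other hand, the anti-invariant part of $\Ic'\cap\Ic_{\nu+2,1}$ is spanned by three elements. These are the derivatives of two elements of $\Ic_{\nu+2,0}$, and $\pi\,\tau\langle X_0,X_0\rangle$. Thus $\Ic'\ne\Ic$.

Suppose that $M=2$. Write $\prod_j(u-y_j^2)=(u-x_1^2)P(u)+c$. The $e$ non-leading coefficients of $P$, together with $c$ and $x_1$, freely generate $\CC[w]$. By Sergeev's theorem, $\Ic'$ contains these coefficients and all the $c\,x_1^k$. The differential algebra generated by the $c\,x_1^k$ satisfies \eqref{cond} with $(v_1,v_2)=(c,x_1)$. It is the algebra of affine supersymmetric polynomials of $\gl_{1|1}$. By \cite{mm}, if $c$ and $x_1$ are given weight $1$, its Hilbert series is $\sum_dq^d/(q)_d^2=\Fc(q,q)$. So it attains the bound of Proposition~\ref{prop:bound} in every bidegree, and $\Ic'=\Ic$ by \eqref{hilb}.

Finally, suppose that $M$ is odd, and indicate $m,n$ by subscripts. The algebra $\Ic'_{m,n}$ is generated by the power sums $\sum_ix_i^{2k}-\sum_jy_j^{2k}$. Setting the last two variables $z_k$ to zero maps $\Ic'_{m+1,n+1}$ onto $\Ic'_{m,n}$. The leading term of an element of the kernel involves one of the last two variables $v_k$. By Proposition~\ref{prop:bound} and \eqref{hilb}, the Hilbert series of the kernel is at most $\ch\Ic_{m+1,n+1}-\ch\Ic_{m,n}$. Hence the codimension of $\Ic'_{m+k,n+k}$ in $\Ic_{m+k,n+k}$, in a fixed weight $s$, is a nondecreasing function of $k$. It vanishes for $k\geqslant s$, because the power sums of degrees at most $s$ are then differentially independent, while $\z(\wh\g)$ is generated by one vector in each of the weights $2,4,\dots$.
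\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compl}]
We follow the filtration argument of \cite[Sec.~4.3]{f}. It needs one modification, since $\Ic$ may not be generated by $\Sr(\g)^\g$.

The space $\gr V_\ell$ is the algebra of polynomial functions of $X(t)\in t^{-\ell}\g[[t]]$. Multiplication by $t^\ell$ commutes with the action of $\g[t]$. So the symbol of an element $A\in V_\ell^{\g[t]}$ of degree $d$ has the form $P(t^\ell X(t))$, with $P\in\Ic$ homogeneous of degree $d$. Define functions $P_i$ of $Z(t)\in\g[[t]]$ by the finite expansion
\[
P\big((z+t)^\ell Z(t)\big)=\sum_iz^iP_i\big(Z(t)\big).
\]
They are homogeneous of degree $d$ and belong to $\Ic$, because multiplication by $(z+t)^\ell$ also commutes with $\g[t]$. By Theorem~\ref{thm:main}, each nonzero $P_i$ is the symbol of a vector $S_i\in\z(\wh\g)$.

By the formula for vertex operators as normally ordered products, the coefficients of $Y(S_i,z)$ have images of degree at most $d$ in $V_\ell$. Their components of degree $d$ are the coefficients of $P_i(X(z+t))$, where $X(z+t)$ is expanded in nonnegative powers of $t$. Now
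\[
\sum_iz^iP_i\big(X(z+t)\big)=P\big((z+t)^\ell X(z+t)\big)
\]
is a power series in $z$ with constant term $P(t^\ell X(t))$. Hence the image of the constant term of $\sum_iz^iY(S_i,z)$ has the same symbol as $A$. Induction on $d$ proves the first statement. The second follows because a central element of $\wt\U_\cri$ has a $\g[t]$-invariant image in every $V_\ell$, and the centre is closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
As in \cite{ry}, we pass to the Poisson centraliser. By \eqref{hch}, the symbol of $\Phi_2$ is a nonzero multiple of $\langle X_0,X_0\rangle$. By Theorem~\ref{thm:main} and induction on the degree, it is enough to show that any $f\in\Sr(\g_-)$ which Poisson commutes with $\langle X_0,X_0\rangle$ belongs to $\Ic$. To suppress signs, we work with even points of $\g$ over a Grassmann algebra.

Define $\g$-valued functions $C_j$ by $Y[j]f=\langle Y,C_j\rangle$. Up to sign, the derivative of $f$ along the field $[Z(t),X(t)]$ is $\sum_j\langle Z_j,C_j\rangle$, where $Z(t)$ may depend on $X$. The Hamiltonian field of $\langle X_0,X_0\rangle$ is a nonzero multiple of this field for $Z=(X-X_0)/t$. Hence
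\begin{equation}\label{ham}
\sum_{j\geqslant0}\langle X_{j+1},C_j\rangle=0.
\end{equation}
Suppose that $f\notin\Ic$, and let $k$ be maximal with $C_k\ne0$. The operator $Y[k+1]$ annihilates all the $C_j$, because $t^{k+1}\g[t]$ is an ideal of $\g[t]$ which annihilates $f$. It also annihilates $X_0,\dots,X_k$, and it sends $X_{k+1}$ to $\pm[Y,X_0]$. Applying it to \eqref{ham}, we get $[X_0,C_k]=0$. Furthermore, for odd $i$ the series $Z=t^kX(t)^i$ takes values in $\g$ and commutes with $X(t)$. This gives $\langle X_0^i,C_k\rangle=0$.

We have obtained a system of linear equations for $C_k$. At a generic point $X_0\in\h$ it has only the zero solution, since the centraliser of $X_0$ is $\h$, which is spanned by the odd powers of $X_0$. So some square subsystem has a nonzero determinant modulo the odd variables. Therefore $C_k=0$, a contradiction.
\end{proof}

\begin{remark}
(i) For even $M$, the vectors $\Phi_k$ and the single Pfaffian-type vector do not generate $\z(\wh\g)$, contrary to \cite[Conjecture~2.4]{mnr} and its form in \cite{lmz}. Indeed, a Segal--Sugawara vector of weight $\nu$ lies in $\Ac+\CC S$. Since $r\geqslant2$, there are two determinants $D_I$ of weight $\nu+2$. Their span meets the differential algebra generated by $\Rc^{H'}$ and $D$ only in the line $\CC\,\tau^2D$.

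(ii) The lower bound depends on the explicit vectors $\Phi_k$. For this reason, our argument does not cover the exceptional Lie superalgebras.
\end{remark}

\end{document}
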